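\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\ve}{{\mathbf e}}
\newcommand{\vh}{{\mathbf h}}
\newcommand{\vx}{{\mathbf x}}
\newcommand{\vy}{{\mathbf y}}
\newcommand{\rL}{{\mathrm L}}
\newcommand{\rS}{{\mathrm S}}
\DeclareMathOperator{\cod}{codim}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lead}{lt}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}

\title[The Subgroup Growth Constant]{The Subgroup Growth Constant of Profinite Chevalley Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

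\begin{document}

\begin{abstract}
Let $\bG$ be a simple simply connected Chevalley group scheme and $p$ a prime not dividing the determinant of its Cartan matrix. We prove that the first congruence subgroup of $\bG(\bF_p[[t]])$ has $p^{k^2/8+O(k^{3/2})}$ subgroups of index $p^k$. The constant $\frac18$ is the least possible for a pro-$p$ group that is not $p$-adic analytic. The proof combines a container argument for subgroups with a sharp codimension estimate for commutators in the Lie algebra of $\bG$. The latter settles a conjecture of Capdeboscq, Kirkina and Rumynin.
\end{abstract}

\maketitle

Given a finitely generated profinite group $G$, we write $a_n(G)$ for the number of its open subgroups of index $n$, and put $s_n(G)=a_1(G)+\dots+a_n(G)$. The general theory of these sequences is the subject of the book of Lubotzky and Segal \cite{LS}.

Among pro-$p$ groups, the $p$-adic analytic ones are exactly those with polynomial subgroup growth, by a theorem of Lubotzky and Mann \cite{LM}. Shalev \cite{Sh} finds a gap above polynomial growth: a pro-$p$ group is already $p$-adic analytic if $a_n(G)\leq n^{c\log_pn}$ for all large $n$ and some $c<\frac18$. Mann asks how far the number $\frac18$ can be raised. Barnea and Guralnick \cite{BG} show that it cannot be raised beyond $\frac12$, by proving that
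$$a_{p^k}(SL_2^1(\bF_p[[t]]))\leq p^{k(k+5)/2}\qquad (p>2).$$

Now let $\bG$ be any simple simply connected Chevalley group scheme, of rank $l$ and dimension $m$, and let $G(i)$ be the kernel of reduction modulo $t^i$ on $\bG(\bF_p[[t]])$. Apart from exceptions in characteristic $2$, Lubotzky and Shalev \cite{LSh} bound $\log_pa_{p^k}(G(1))$ by a quadratic function of $k$. Ab\'ert, Nikolov and Szegedy \cite{ANS} obtain the leading coefficient $\frac72$, independent of $\bG$. For $l\geq2$ the best estimate known to us is due to Capdeboscq, Kirkina and Rumynin \cite{CKR}. They call $p$ \emph{tolerable} if all proper ideals of the Lie algebra of $\bG$ in characteristic $p$ are central, and for such $p$ they prove
\begin{equation}\label{eq:CKR}
\log_pa_{p^k}(G(1))\leq (3+4v)\frac{k(k-1)}2+mk,
\end{equation}
where $v\in(0,\frac23]$ is their ridgeline number. In rank $2$ and very good characteristic they replace $3+4v$ by $3$.

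Our aim is to find the true leading coefficient. Let $\fg$ be the Lie algebra of $\bG$ over a field $\bK$ of characteristic $p\geq0$. In statements about groups, $\bK=\bF_p$.

\begin{defn}\label{defn:adm}
The characteristic $p$ is \emph{admissible} unless $p=2$ and $\bG$ has type $A_1$, $B_l$ or $C_l$.
\end{defn}

\begin{defn}\label{defn:const}
Let $p$ be admissible, and let $r$ be the nullity over $\bK$ of the Cartan matrix of $\bG$. We put
$$\rho=\frac m{m-r},\qquad c_+=2\rho-1=\frac{m+r}{m-r},\qquad\text{and, if $p>0$,}\qquad c_-=\frac{pm+(p-2)r}{pm-(p-1)r}.$$
\end{defn}

Every tolerable prime is admissible, and $r$ is the dimension of the centre of $\fg$ (see Section~\ref{sec:small}). If $r=0$, as happens in every very good characteristic, then $\rho=c_+=c_-=1$. The other cases are listed in Appendix~\ref{app}. Here is our main result.

\begin{theorem}\label{thm:1}
Let $p$ be an admissible prime for $\bG$, and put $\kappa(c)=\frac{c^2}{4(c+1)}$. There is a constant $C$, depending only on $m$, such that for all $k\geq1$
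\begin{equation}\label{eq:main}
\kappa(c_-)k^2-Ck\ \leq\ \log_pa_{p^k}(G(1))\ \leq\ \kappa(c_+)k^2+Ck^{3/2}.
\end{equation}
In particular, whenever $p$ does not divide the determinant of the Cartan matrix,
$$a_{p^k}(G(1))=p^{\frac18k^2+O(k^{3/2})}\qquad\text{and}\qquad s_n(\bG(\bF_p[[t]]))=n^{(\frac18+o(1))\log_pn}.$$

For every admissible $p$ and every $k$ we also have the explicit estimate
\begin{equation}\label{eq:explicit}
\log_pa_{p^k}(G(1))\leq c_+\frac{k(k-1)}2+mk.
\end{equation}
\end{theorem}

We always have $c_+\leq\frac97$. Thus (\ref{eq:explicit}) improves on (\ref{eq:CKR}) and on its rank $2$ version for each $k\geq2$, while the leading coefficient $\kappa(c_+)$ never exceeds $\frac{81}{448}<0.181$. If $r>0$, then $\kappa(c_-)>\frac18$, so the condition on the determinant is necessary for the constant $\frac18$. We do not determine the exact constant when $r>0$, and we do not treat the inadmissible cases.

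Applied to $SL_2$ for odd $p$ and to $SL_3$ for $p=2$, the theorem shows that Shalev's constant $\frac18$ cannot be raised for any prime. As we recall, Barnea, Klopsch and Schlage-Puchta have announced in lectures an answer to Mann's question using the Nottingham group. We know of no written account, and we claim no priority for this particular consequence.

Like the earlier proofs, ours passes to the graded Lie algebra of $G(1)$. It has two new ingredients. The first is an estimate that treats all degrees at once.

\begin{theorem}\label{thm:2}
Let the characteristic of $\bK$ be admissible. Suppose that $U_i$, $V_i$, $W_i$ $(i\geq0)$ are subspaces of $\fg$ with $[U_i,V_j]\subseteq W_{i+j}$ for all $i,j$. Then
$$\sum_{i\geq0}\cod W_i\leq\rho\sum_{i\geq0}(\cod U_i+\cod V_i).$$
In particular, $\cod[U,V]\leq\rho\,(\cod U+\cod V)$ for all subspaces $U,V$ of $\fg$.
\end{theorem}

The constant $\rho$ is optimal: take for $U$ the centre and for $V$ the whole of $\fg$. By extension of scalars the theorem holds for forms of $\fg$ too. The last inequality is proved with the constant $2$ in \cite{ANS} and with the constant $1+v$ in \cite{CKR}. It is conjectured in \cite{CKR}, and verified there in rank $2$, that the constant $1$ suffices in zero or very good characteristic. Theorem~\ref{thm:2} confirms this.

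Theorem~\ref{thm:2} bounds the number of generators of an open subgroup. However, if the largest number of generators of a subgroup of index $p^k$ is asymptotic to $ck$, the standard counting arguments only place the leading coefficient between $\kappa(c)$ and $c/2$ \cite[Proposition 1]{BSP}. For $c=1$ these are $\frac18$ and $\frac12$. Our second ingredient closes this gap. For a non-empty subset $X$ of a finite $p$-group $P$, write $\ind X=\log_p(|P|/|X|)$.

\begin{theorem}\label{thm:3}
Let $p$ be an admissible prime, $N\geq2$ and $P=G(1)/G(N)$. Let $T$ be a positive integer with $|P|\leq p^{T^2}$. There is a family of at most $|P|^{100T}$ pairs $(K,X)$, where $K$ is a subgroup and $X$ is a subset of $P$, with the following properties.
\begin{enumerate}
\item Every subgroup $H$ of $P$ satisfies $K\subseteq H\subseteq X$ for some pair in the family.
\item Every pair in the family satisfies $\ind K\leq2\rho\ind X+C_0T$, where $C_0=5m(m+47)$.
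\end{enumerate}
\end{theorem}

The sets $X$ are constructed by the container method of Kleitman and Winston \cite{KW}.

\section{Proof of Theorem~\ref{thm:1}}\label{sec:main}

In this section we take Theorems~\ref{thm:2} and~\ref{thm:3} for granted. We use the following standard facts about the congruence filtration (cf.\ \cite{LSh,ANS}). For $1\leq i\leq j\leq2i$ the group $G(i)/G(j)$ is isomorphic to the additive group of $\fg\otimes(t^i)/(t^j)$, and conjugation corresponds to the adjoint action. In particular, $G(i)/G(i+1)\cong\fg$. Moreover, $[G(i),G(j)]\subseteq G(i+j)$, and on the successive quotients the commutator induces the bracket of $\fg$.

For a closed subgroup $H$ of $G(1)$, let $\gr_iH\subseteq\fg$ be the image of $H\cap G(i)$ in $G(i)/G(i+1)$. Then $\log_p|G(1):H|=\sum_{i\geq1}\cod\gr_iH$. We write $\Phi(H)$ for the Frattini subgroup and $d(H)=\log_p|H:\Phi(H)|$ for the least number of generators.

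\begin{lemma}\label{lem:gen}
If $H$ is an open subgroup of index $p^k$ in $G(1)$, then $d(H)\leq m+c_+k$ and $H\supseteq G(2k+2)$.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:2} applies to $U_i=V_i=\gr_{i+1}H$ and $W_i=\gr_{i+2}\Phi(H)$. It gives
$$k+d(H)=\log_p|G(1):\Phi(H)|\leq m+2\rho k,$$
which is the first claim.

Let $j\geq2k+2$. The sets $\{i,j-i\}$ with $1\leq i\leq k+1$ are disjoint, and $\gr_iH\neq\fg$ for at most $k$ values of $i$. So $\gr_iH=\gr_{j-i}H=\fg$ for some $i$. Since $[\fg,\fg]=\fg$ by Theorem~\ref{thm:2}, we get $\gr_jH=\fg$. The second claim follows.
\end{proof}

A subgroup of index $p^{i+1}$ is maximal in some subgroup $H$ of index $p^i$, and $H$ has fewer than $p^{d(H)}$ maximal subgroups. As in \cite[Lemma 4.1]{LSh}, this gives $\log_pa_{p^k}(G(1))\leq\sum_{i=0}^{k-1}(m+c_+i)$, which is (\ref{eq:explicit}).

For the upper bound in (\ref{eq:main}) we count the subgroups that belong to one pair $(K,X)$.

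\begin{lemma}\label{lem:count}
Let $K$ be a subgroup and $X$ a non-empty subset of a finite $p$-group $P$. Suppose that $\ind X=k-x$ and $\ind K=k+y$, where $k$ is an integer and $x,y\geq0$. Then at most $4p^{xy}$ subgroups $H$ of index $p^k$ satisfy $K\subseteq H\subseteq X$.
\end{lemma}

\begin{proof}
For such an $H$, the vector space $H/K\Phi(H)$ has dimension at most $y$. So $y$ independent uniformly random elements span it with probability at least $\prod_{i\geq1}(1-p^{-i})>\frac14$. Hence at least $\frac14|H|^y$ tuples in $X^y$ generate $H$ together with $K$. Different subgroups use different tuples, and $|X|=p^x|H|$.
\end{proof}

Take $N=2k+2$ and $T=\lceil\sqrt{m(2k+1)}\,\rceil$. By Lemma~\ref{lem:gen} it suffices to count the subgroups of index $p^k$ in $P=G(1)/G(N)$, a group of order $p^{m(2k+1)}$. Suppose that a pair $(K,X)$ from Theorem~\ref{thm:3} encloses at least one of them, and define $x,y\geq0$ as in Lemma~\ref{lem:count}. Property (2) reads $k+y\leq2\rho(k-x)+C_0T$, that is,
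$$(c_++1)x+y\leq c_+k+C_0T.$$
The inequality between the arithmetic and geometric means now bounds $xy$. Summing over all pairs, we obtain
$$\log_pa_{p^k}(G(1))\leq100\,T^3+2+\frac{(c_+k+C_0T)^2}{4(c_++1)}=\kappa(c_+)k^2+O(k^{3/2}).$$
Here and below, the constants in $O(\cdot)$ depend only on $m$.

For the lower bound we count subspaces in a large elementary abelian section, as Shalev does \cite{Sh}.

\begin{lemma}\label{lem:lower}
Put $\mu=m-r+r/p$. For every $N\geq1$ there is an open subgroup $A$ of $G(1)$ with
$$\log_p|G(1):A|=\mu N+O(1)\qquad\text{and}\qquad d(A)\geq c_-\mu N-O(1).$$
\end{lemma}

\begin{proof}
Choose cocharacters $\chi_1,\dots,\chi_r$ of a split maximal torus of $\bG$ that are linearly independent modulo $p$ and whose pairings with all roots are divisible by $p$. They exist by the definition of $r$, and their differentials span an $r$-dimensional subspace $\fz$ of $\fg$. For $i\geq1$ consider the abelian subgroup
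$$S(i)=\{\chi_1(\lambda_1)\cdots\chi_r(\lambda_r)\mid\lambda_1,\dots,\lambda_r\in1+t^i\bF_p[[t]]\}\subseteq G(i),$$
which is trivial if $r=0$. By linear independence, $\gr_jS(i)=\fz$ for all $j\geq i$. Hence $|S(i)G(N):G(N)|=p^{r(N-i)}$ for $i\leq N$.

Put $N_1=\lceil N/p\rceil$ and $N_2=\lceil2N/p\rceil$, so that $N_1\leq N_2\leq N$, and let $A=S(N_1)G(N)$. Then
$$\log_p|G(1):A|=m(N-1)-r(N-N_1)=\mu N+O(1).$$
The value of a root on an element of $S(N_1)$ is the $p$-th power of an element of $1+t^{N_1}\bF_p[[t]]$, so it is $1$ modulo $t^N$. Therefore $S(N_1)$ centralises $G(N)/G(2N)$, and $A/G(2N)$ is abelian. Its subgroup $S(N_2)G(N)/G(2N)$ has exponent $p$. Consequently,
$$d(A)\geq mN+r(N-N_2)=c_-\mu N+O(1).\qedhere$$
\end{proof}

Write $c=c_-$ and apply the lemma with $N=\big\lfloor\frac{(c+2)k}{2(c+1)\mu}\big\rfloor$. We may assume that $k$ is large in terms of $m$, since smaller $k$ are covered by increasing $C$. The integer $x=k-\log_p|G(1):A|$ satisfies
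$$x=\frac{ck}{2(c+1)}+O(1)\qquad\text{and}\qquad d(A)-x\geq\frac{ck}2-O(1).$$
The space $A/\Phi(A)$ has at least $p^{x(d(A)-x)}$ subspaces of codimension $x$, and their preimages have index $p^k$ in $G(1)$. This proves (\ref{eq:main}).

Finally, let $q=|\bG(\bF_p)|$. If $H$ has index at most $n$ in $\bG(\bF_p[[t]])$, then $H\cap G(1)$ has index at most $n$ in $G(1)$. Moreover, $H$ is a union of at most $q$ of the at most $qn$ cosets of $H\cap G(1)$. Hence
$$s_{\lfloor n/q\rfloor}(G(1))\leq s_n(\bG(\bF_p[[t]]))\leq(qn)^qs_n(G(1)).$$
If $p$ does not divide the determinant of the Cartan matrix, then $p$ is admissible and $\kappa(c_\pm)=\kappa(1)=\frac18$. The remaining assertions of Theorem~\ref{thm:1} follow.

\section{Centres and small primes}\label{sec:small}

Let $\Sigma$ be the root system of $\bG$ and write $\fg=\fh\oplus\bigoplus_{\alpha\in\Sigma}\bK\ve_\alpha$, where the $\ve_\alpha$ come from a Chevalley basis. As $\bG$ is simply connected, $\fh$ is the coroot lattice tensored with $\bK$, and $\vh_\alpha=[\ve_\alpha,\ve_{-\alpha}]$ is the image of the coroot $\alpha^\vee$. Thus the common kernel $\fz\subseteq\fh$ of the roots has dimension $r$, and the roots span a subspace of dimension $l-r$ in $\fh^*$.

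The Cartan matrix has determinant $2$ in types $A_1$, $B_l$, $C_l$, and determinant $1$ in types $F_4$, $G_2$. So in admissible characteristic $r>0$ occurs only in simply-laced types of rank at least $2$. The intolerable primes are the inadmissible ones together with $p=2$ for $F_4$ and $p=3$ for $G_2$ \cite[Section 2]{CKR}. The last two cases cause us no trouble, because we need neither simplicity nor an invariant form. We only need certain structure constants to be non-zero.

If $\alpha$, $\beta$, $\alpha+\beta$ are roots, then $[\ve_\alpha,\ve_\beta]=\pm(q+1)\ve_{\alpha+\beta}$, where $q$ is the largest integer such that $\beta-q\alpha$ is a root \cite[25.2]{Hum}. We record three instances. When there is only one root length, all roots are called long.
\begin{enumerate}
\item[(R1)] Except in types $A_1$ and $C_l$ (including $B_2=C_2$), there are long roots $\alpha,\beta$ whose sum is a long root. For them $[\ve_\alpha,\ve_\beta]=\pm\ve_{\alpha+\beta}$.
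\item[(R2)] In types $C_l$ $(l\geq3)$, $F_4$ and $G_2$, there are short roots $\alpha,\beta$ whose sum is a short root. The structure constant is $\pm2$ in type $G_2$ and $\pm1$ otherwise.
\item[(R3)] In types $B_l$, $C_l$ $(l\geq2)$ and $G_2$, there are short roots $\alpha,\beta$ whose sum is a long root. The structure constant is $\pm3$ in type $G_2$ and $\pm2$ otherwise. In addition, $[\ve_{-\alpha},\ve_{\alpha+\beta}]=\pm\ve_\beta$.
\end{enumerate}

In admissible characteristic \emph{no root vanishes on $\fh$}. Indeed, if $p\neq2$, then $\alpha(\vh_\alpha)=2\neq0$. If $p=2$, then (R1), (R2) and the action of the Weyl group provide for each root $\alpha$ a root $\beta$ with $\alpha(\vh_\beta)=-1$. In particular, the centre of $\fg$ lies in $\fh$ and equals $\fz$.

\section{Proof of Theorem~\ref{thm:2}}\label{sec:lie}

We first make the subspaces homogeneous for the grading by the root lattice. Degenerations of this kind are standard: see \cite{DKK} for subspaces of Lie algebras and \cite{ST} for the related problem of slice rank.

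Fix a total order on the root lattice compatible with addition. For $0\neq\vx\in\fg$, let $\ini(\vx)$ be the non-zero homogeneous component of $\vx$ of highest weight, where $\fh$ has weight $0$. For a subspace $U$, let $\ini(U)$ be the span of all $\ini(\vx)$ with $0\neq\vx\in U$. It is the graded space associated with a filtration of $U$, so $\dim\ini(U)=\dim U$. The bracket $[\ini(\vx),\ini(\vy)]$ is either zero or equal to $\ini([\vx,\vy])$. Hence $[\ini(U),\ini(V)]\subseteq\ini([U,V])$.

In Section~\ref{sec:sets} we shall need the following stronger form of the theorem.

\begin{prop}\label{prop:lie}
Under the hypotheses of Theorem~\ref{thm:2}, put $\widetilde V_i=\ini(V_0)+\dots+\ini(V_i)$ and
$$u=\sum_{i\geq0}\cod U_i,\qquad v=\sum_{i\geq0}\cod\widetilde V_i,\qquad w=\sum_{i\geq0}\cod W_i.$$
Then $w\leq\rho(u+v)$.
\end{prop}

The first inequality of Theorem~\ref{thm:2} follows because $\cod\widetilde V_i\leq\cod V_i$. For the second, take $U_0=U$, $V_0=V$, $W_0=[U,V]$ and $U_i=V_i=W_i=\fg$ for $i>0$.

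We now prove the proposition. We may assume that $u$ and $v$ are finite. After applying $\ini$, we may also assume that all $U_i$, $V_i$, $W_i$ are homogeneous. For a root $\alpha$ put
\begin{align*}
u_\alpha&=\#\{i\mid\ve_\alpha\notin U_i\},& u'_\alpha&=\#\{i\mid\alpha(U_i\cap\fh)=0\},\\
v_\alpha&=\#\{i\mid\ve_\alpha\notin\widetilde V_i\},& v'_\alpha&=\#\{i\mid\alpha(\widetilde V_i\cap\fh)=0\},\\
w_\alpha&=\#\{i\mid\ve_\alpha\notin W_i\},& w'_\alpha&=\#\{i\mid\vh_\alpha\notin W_i\}.
\end{align*}
The numbers in the first two rows are finite, as $\alpha(\fh)\neq0$. Observe that $v_\alpha$ is the least $j$ with $\ve_\alpha\in V_j$, and $v'_\alpha$ is the least $j$ with $\alpha(V_j\cap\fh)\neq0$.

Suppose that $\alpha+\beta$ is a root and $[\ve_\alpha,\ve_\beta]\neq0$. Then $\ve_\alpha\in U_i$ implies $\ve_{\alpha+\beta}\in W_{i+v_\beta}$, and therefore
\begin{equation}\label{eq:roots}
w_{\alpha+\beta}\leq u_\alpha+v_\beta.
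\end{equation}
The same reasoning for the brackets $[\fh,\ve_\alpha]$, $[\ve_\alpha,\fh]$ and $[\ve_\alpha,\ve_{-\alpha}]$ gives
\begin{equation}\label{eq:cartan}
w_\alpha\leq u'_\alpha+v_\alpha,\qquad w_\alpha\leq u_\alpha+v'_\alpha,\qquad w'_\alpha\leq u_\alpha+v_{-\alpha}.
\end{equation}
In particular, $w_\alpha$ and $w'_\alpha$ are finite.

Put $x_\alpha=u_\alpha+v_\alpha$ and $x'_\alpha=u'_\alpha+v'_\alpha$. Let $\Delta$ be a set of roots that are linearly independent in $\fh^*$. At most $j$ of them vanish on a subspace of codimension $j$ in $\fh$. Let $\Delta'$ be a set of roots such that the $\vh_\alpha$, $\alpha\in\Delta'$, span $\fh$. A subspace of codimension $j$ in $\fh$ misses $\vh_\alpha$ for at least $j$ roots $\alpha\in\Delta'$. Summing over $i$, we get
\begin{equation}\label{eq:totals}
u+v\geq\sum_{\alpha\in\Sigma}x_\alpha+\sum_{\alpha\in\Delta}x'_\alpha,\qquad w\leq\sum_{\alpha\in\Sigma}w_\alpha+\sum_{\alpha\in\Delta'}w'_\alpha.
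\end{equation}

The conditions under which (\ref{eq:roots}), (\ref{eq:cartan}) and (\ref{eq:totals}) hold are invariant under the Weyl group, so we may average each inequality over that group. It is transitive on the roots of each length. We use the subscripts $\rL$ and $\rS$ for the mean value over long and short roots, respectively. Then (\ref{eq:cartan}) yields
\begin{equation}\label{eq:avg}
2w_\rL\leq x_\rL+x'_\rL,\qquad w'_\rL\leq x_\rL,
\end{equation}
and likewise for $\rS$ when short roots exist.

\subsection{One root length}
Using (\ref{eq:totals}) with $|\Delta|=l-r$ and $|\Delta'|=l$, we have
$$u+v\geq|\Sigma|x_\rL+(l-r)x'_\rL,\qquad w\leq|\Sigma|w_\rL+lw'_\rL.$$
Put $\theta=\rho(l-r)$. Then $0\leq2\theta\leq2l\leq|\Sigma|$ and $m-\theta=\rho(m-l)=\rho|\Sigma|$. If $l\geq2$, then $w_\rL\leq x_\rL$ by (R1) and (\ref{eq:roots}). If $l=1$, then $r=0$ and $|\Sigma|=2\theta$. In both cases (\ref{eq:avg}) gives
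$$w\leq(|\Sigma|-2\theta)x_\rL+\theta(x_\rL+x'_\rL)+lx_\rL=(m-\theta)x_\rL+\theta x'_\rL\leq\rho(u+v).$$

\subsection{Two root lengths}
Here $r=0$, and we must show that $w-u-v\leq0$. Put $\delta_\rL=w_\rL-x_\rL$ and $\delta_\rS=w_\rS-x_\rS$. By (\ref{eq:avg}), we have $w'_\rL-x'_\rL\leq-2\delta_\rL$ and $w'_\rS-x'_\rS\leq-2\delta_\rS$.

Let $\Sigma$ have $n_\rL$ long and $n_\rS$ short roots. Suppose that a set of $l_\rL$ long and $l_\rS$ short roots can serve as both $\Delta$ and $\Delta'$. Then (\ref{eq:totals}) implies
\begin{equation}\label{eq:two}
w-u-v\leq(n_\rL-2l_\rL)\delta_\rL+(n_\rS-2l_\rS)\delta_\rS.
\end{equation}
The simple roots form such a set, and we use them unless we say otherwise.

Whenever the roots in (R1), (R2) or (R3) exist and the structure constants are non-zero in $\bK$, inequality (\ref{eq:roots}) gives, respectively,
$$\delta_\rL\leq0,\qquad\delta_\rS\leq0,\qquad\delta_\rL+2\delta_\rS\leq0.$$
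The last of these is the sum of $w_\rL\leq u_\rS+v_\rS$, $w_\rS\leq u_\rS+v_\rL$ and $w_\rS\leq u_\rL+v_\rS$. We go through the types, remembering that $p\neq2$ for $B_l$ and $C_l$.

{\bf Case 1:} $B_l$, $l\geq3$. The right side of (\ref{eq:two}) is
$$2(l-1)^2\delta_\rL+2(l-1)\delta_\rS=(l-1)(2l-3)\delta_\rL+(l-1)(\delta_\rL+2\delta_\rS).$$
It is non-positive by (R1) and (R3).

{\bf Case 2:} $C_l$, $l\geq3$. The right side is
$$2(l-1)\delta_\rL+2(l-1)^2\delta_\rS=2(l-1)(l-3)\delta_\rS+2(l-1)(\delta_\rL+2\delta_\rS).$$
It is non-positive by (R2) and (R3).

{\bf Case 3:} $F_4$. The right side is $20\delta_\rL+20\delta_\rS$. We use (R1) and (R2), in any characteristic.

{\bf Case 4:} $G_2$. The right side is $4\delta_\rL+4\delta_\rS=2\delta_\rL+2(\delta_\rL+2\delta_\rS)$. We use (R1) and (R2) if $p\neq2$, and (R1) and (R3) if $p=2$.

{\bf Case 5:} $B_2$. The simple roots give $w-u-v\leq2\delta_\rL+2\delta_\rS$. Two orthogonal long roots can also serve as $\Delta=\Delta'$, because for them the matrix $(\alpha(\vh_\beta))$ is twice the identity. They give $w-u-v\leq4\delta_\rS$. Hence $3(w-u-v)\leq4(\delta_\rL+2\delta_\rS)\leq0$ by (R3).

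This proves Proposition~\ref{prop:lie}, and with it Theorem~\ref{thm:2}.

\section{Proof of Theorem~\ref{thm:3}: Commutators of Subsets}\label{sec:sets}

Let $p$ be an admissible prime and $P=G(1)/G(N)$. In this section we carry Proposition~\ref{prop:lie} over to arbitrary subsets of $P$, assuming control of only a small proportion of their commutators. Our conventions are $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, so that
\begin{equation}\label{eq:comm}
[ax,z]=[a,z]^x[x,z],\qquad[a,bz]=[a,z][a,b]^z.
\end{equation}

List the Chevalley basis of $\fg$ as $\vx_1,\dots,\vx_m$ in non-decreasing order of weight. An element $1\neq g\in P$ has \emph{degree} $i$ if it comes from $G(i)\setminus G(i+1)$. Its \emph{leading term} $\lead(g)$ is then its image in $G(i)/G(i+1)\cong\fg$. The \emph{position} of $g$ is the pair $(i,j)$, where $j$ is the largest index such that $\vx_j$ occurs in $\lead(g)$.

There are $m(N-1)$ positions. Order them by increasing $i$ and, for fixed $i$, by decreasing $j$. Then there is a chain of subgroups $P=P_0>P_1>\dots>P_{m(N-1)}=1$, with all indices equal to $p$, such that $P_{q-1}\setminus P_q$ is the set of elements having the $q$-th position.

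For a non-empty set $X\subseteq P$ and $1\leq i<N$, let $\gr_iX$ be the span of the leading terms of the elements of degree $i$ in $XX^{-1}$. For $i\geq N$ put $\gr_iX=\fg$. For subgroups this agrees with Section~\ref{sec:main}, on taking preimages in $G(1)$.

Given a set $J$ of positions, call $Y\subseteq P$ a \emph{$J$-set} if the position of $y'y^{-1}$ lies in $J$ for all distinct $y,y'\in Y$. Let $\omega_J(X)$ be the largest size of a $J$-set contained in $X$. The next lemma is a form of a known product inequality for Gallai colourings (cf.\ \cite{FGP}).

\begin{lemma}\label{lem:tree}
Let $X$ be a non-empty subset of $P$.
\begin{enumerate}
\item If $J_1,\dots,J_s$ are disjoint sets of positions, then $\sum_a\big(|J_a|-\log_p\omega_{J_a}(X)\big)\leq\ind X$.
\item $\sum_{i\geq1}\cod\gr_iX\leq\ind X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $|J|=1$, then $\omega_J(X)\leq p$. So, after adding singletons, we may assume that the $J_a$ cover all positions. The claim becomes $|X|\leq\prod_a\omega_{J_a}(X)$, and we prove it by induction on $|X|$. It is clear for $|X|=1$.

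Otherwise, choose $q$ such that $X$ lies in one right coset of $P_{q-1}$ but not in one right coset of $P_q$. The right cosets of $P_q$ split $X$ into smaller non-empty parts $X_b$. We may suppose that the $q$-th position is in $J_1$. A union of $J_1$-sets, one from each part, is a $J_1$-set. Hence
$$|X|=\sum_b|X_b|\leq\sum_b\omega_{J_1}(X_b)\prod_{a>1}\omega_{J_a}(X)\leq\prod_a\omega_{J_a}(X).$$

(2) Let $J$ be the set of positions that do not occur in $XX^{-1}$. Then $\omega_J(X)=1$, so $|J|\leq\ind X$ by (1). Elements of equal degree and distinct positions have linearly independent leading terms. Therefore $\sum_i\cod\gr_iX\leq|J|$.
\end{proof}

\begin{prop}\label{prop:sets}
Let $K$ be a subgroup of $P$, let $X,Z$ be non-empty subsets of $P$, and let $E\geq0$ be an integer. If $[x,z]\in K$ for at least $p^{-E}|X||Z|$ pairs $(x,z)\in X\times Z$, then
$$\ind K\leq\rho(\ind X+\ind Z)+m+4\rho m(E+m+1).$$
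\end{prop}

\begin{proof}
Form a bipartite graph on disjoint copies of $X$ and $Z$ by joining $x$ to $z$ if $[x,z]\in K$. Put $M=p^{E+m+1}$ and $\varepsilon_j=2^{-j}p^{-E}$, so that $\varepsilon_j\geq2/M$ for $j\leq m$. For $0\leq D<N$, let $J(j,D)$ be the set of the $D$ positions $(i,j)$ with $i\leq D$.

Starting from $X_0=X$ and $Z_0=Z$, we construct non-empty sets $X_j\subseteq X_{j-1}$ and $Z_j\subseteq Z_{j-1}$, for $j=1,\dots,m$, with at least $\varepsilon_j|X_j||Z_j|$ edges between them.

In step $j$, delete one at a time any vertex of $X_{j-1}$ with fewer than $\varepsilon_j|Z_{j-1}|$ remaining neighbours, and any vertex of $Z_{j-1}$ with fewer than $\varepsilon_j|X_{j-1}|$ remaining neighbours, for as long as this is possible. Fewer than $2\varepsilon_j|X_{j-1}||Z_{j-1}|$ edges are lost, so some edge survives. Let $X'$ and $Z_j$ be the sets of surviving vertices.

Let $D_j$ be the least $D<N$ such that $Z_j$ contains a $J(j,D)$-set of size $M$; it is positive, as $M>1$. If there is no such $D$, put $D_j=N$ and $X_j=X'$. Otherwise fix a $J(j,D_j)$-set of size $M$ in $Z_j$. The sizes of the neighbourhoods in $X'$ of its elements add up to at least $2|X_{j-1}|$. By inclusion and exclusion, the sizes of their pairwise intersections add up to at least $|X_{j-1}|$. So two distinct elements $z_j,z'_j$ of this set have at least $|X_{j-1}|/M^2$ common neighbours in $X'$. Let $X_j$ be the set of these common neighbours.

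In both cases each vertex of $X_j$ has at least $\varepsilon_j|Z_{j-1}|\geq\varepsilon_j|Z_j|$ neighbours in $Z_j$, so the construction can continue. We also have
$$|X_j|\geq|X_{j-1}|/M^2,\qquad|Z_j|\geq|Z_{j-1}|/M,\qquad\omega_{J(j,D_j-1)}(Z_j)<M.$$
Since $Z_m\subseteq Z_j$ for all $j$, Lemma~\ref{lem:tree} gives
\begin{equation}\label{eq:sizes}
\begin{aligned}
\sum_{i\geq1}\cod\gr_iX_m&\leq\ind X_m\leq\ind X+2m\log_pM,\\
\sum_{j=1}^m(D_j-1)&\leq\ind Z_m+m\log_pM\leq\ind Z+2m\log_pM.
\end{aligned}
\end{equation}

If $D_j<N$, the element $b_j=z'_jz_j^{-1}$ has position $(d_j,j)$ with $d_j\leq D_j$, and we put $\vy_j=\lead(b_j)$. If $D_j=N$, we put $d_j=N$ and $\vy_j=\vx_j$. We claim that
\begin{equation}\label{eq:incl}
[\gr_iX_m,\vy_j]\subseteq\gr_{i+d_j}K\qquad(i\geq1,\ 1\leq j\leq m).
\end{equation}
This is trivial if $i+d_j\geq N$. Otherwise, let $a=x'x^{-1}$ have degree $i$, where $x,x'\in X_m$. Both $x$ and $ax$ are joined to both $z_j$ and $b_jz_j$. The first identity in (\ref{eq:comm}) shows that $[a,z_j]^x$ and $[a,b_jz_j]^x$ lie in $K$. The second then shows that $[a,b_j]^{z_jx}\in K$. The image of this element in $G(i+d_j)/G(i+d_j+1)$ is $[\lead(a),\vy_j]$, which proves (\ref{eq:incl}).

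Thus Proposition~\ref{prop:lie} applies to
$$U_i=\gr_{i+1}X_m,\qquad V_i=\operatorname{span}\{\vy_j\mid d_j=i+1\},\qquad W_i=\gr_{i+2}K.$$
The last basis vector occurring in $\ini(\vy_j)$ is $\vx_j$, so the vectors $\ini(\vy_j)$ form a basis of $\fg$. Hence $\cod\widetilde V_i\leq\#\{j\mid d_j>i+1\}$ and $\sum_i\cod\widetilde V_i\leq\sum_j(D_j-1)$. Using (\ref{eq:sizes}), we conclude that
$$\ind K-m\leq\sum_{i\geq0}\cod W_i\leq\rho(\ind X+\ind Z+4m\log_pM).\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{thm:3}: the Containers}\label{sec:cont}

We need two facts about arbitrary finite $p$-groups. The first will provide the subgroup $K$. The idea of capturing commutators in a subgroup with few generators appears in Sims' enumeration of $p$-groups \cite{Sims}; we ask to capture only a proportion of them. Throughout this section, random elements are uniform and independent. We use repeatedly that the map $g\mapsto g^e$ permutes a finite $p$-group when $p\nmid e$.

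\begin{prop}\label{prop:few}
Let $H$ be a $p$-group of order at most $p^{T^2}$, where $T$ is a positive integer. Then $H$ has a subgroup $K$ with $d(K)\leq10T$ such that $[x,y]\in K$ for at least $p^{-41T}|H|^2$ pairs $(x,y)\in H\times H$.
\end{prop}

\begin{proof}
Take random elements $x_1,\dots,x_{10T+1}$ of $H$. Let $K_j=\langle x_1,\dots,x_j\rangle$, and let $f(j)$ be the expectation of $\log_p|K_j:K_{j-1}|$. Then $\sum_jf(j)\leq T^2$. There are $4T$ even numbers $s$ with $2T+2\leq s\leq10T$, so one of them satisfies $f(s)+f(s+1)\leq T/4$. Fix it and put $z=x_{s+1}$.

For $i\leq s$ let $R_i=\langle x_j\mid j\leq s,\ j\neq i\rangle$, and call $i$ \emph{light} if $|K_s:R_i|\leq p^T$. By symmetry and Markov's inequality, a given index fails to be light with probability at most $f(s)/T$. So the probability that at least $s/2$ indices fail to be light is at most $2f(s)/T$. Similarly, $|K_{s+1}:K_s|>p^T$ with probability at most $f(s+1)/T$. Therefore, with probability at least $\frac12$, there are at least $T+1$ light indices and $|K_{s+1}:K_s|\leq p^T$.

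Suppose that this happens. For $e\in\{0,\dots,p-1\}^s$ put $w_e=x_1^{e_1}\cdots x_s^{e_s}$. At least $p^{T+1}$ vectors $e$ are supported on light indices, while the elements $w_e^z\in K_{s+1}$ lie in at most $p^T$ left cosets of $K_s$. Hence for some $e\neq e'$ the following event occurs:
\begin{equation}\label{eq:event}
\text{the first index at which $e$ and $e'$ differ is light, and }(w_e^{-1}w_{e'})^z\in K_s.
\end{equation}
This event is symmetric in $e$ and $e'$, and there are fewer than $p^{2s}/2$ unordered pairs. So we may fix $e\neq e'$ for which (\ref{eq:event}) has probability at least $p^{-2s}$. Let $i$ be the first index at which they differ. Next, fix the values of the $x_j$ with $j\leq s$, $j\neq i$, so that the conditional probability of (\ref{eq:event}) is still at least $p^{-2s}$. This fixes the subgroup $R=R_i$, and $d(R)\leq10T$.

We have $w_e^{-1}w_{e'}=a\,x_i^{e'_i-e_i}\,b$ with fixed $a,b\in R$. Call this element $x$. Since $p\nmid e'_i-e_i$, the pair $(x,z)$ is uniformly distributed on $H\times H$, and $K_s=\langle R,x\rangle$. Thus a proportion at least $p^{-2s}$ of all pairs $(x,z)\in H\times H$ satisfy
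\begin{equation}\label{eq:good}
|\langle R,x\rangle:R|\leq p^T\qquad\text{and}\qquad[x,z]\in\langle R,x\rangle.
\end{equation}

For a given $x$, let $\eta(x)$ be the proportion of $z\in H$ satisfying (\ref{eq:good}). The corresponding commutators $[x,z]$ lie in at most $p^T$ left cosets of $R$. By the Cauchy--Schwarz inequality, random $z,z'$ satisfy $[x,z]^{-1}[x,z']\in R$ with probability at least $p^{-T}\eta(x)^2$. The mean of this over $x$ is at least $p^{-T-4s}\geq p^{-41T}$.

Substitute $z'=yz$. By (\ref{eq:comm}), $[x,z]^{-1}[x,yz]=[x,y]^z$. So for some $z\in H$ we have $[x,y]^z\in R$ for at least $p^{-41T}|H|^2$ pairs $(x,y)$. Take $K=zRz^{-1}$.
\end{proof}

The second fact is a covering argument in the style of Erd\H{o}s and R\'enyi \cite{ER}, arranged so that the bound does not depend on $p$.

\begin{lemma}\label{lem:cover}
Let $T$ be a positive integer, $Q$ a $p$-group of order at most $p^{2T^2}$, and $S$ a subset with $|S|\geq p^{-41T}|Q|$. Then there are $g_1,\dots,g_{44T}\in Q$ such that the sets $g_{44T}^{e_{44T}}\cdots g_1^{e_1}S$, where $0\leq e_i<p$, cover $Q$.
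\end{lemma}

\begin{proof}
Let $Y\subseteq Q$ have density $\sigma=|Y|/|Q|>0$. For random $g,h\in Q$, the elements $g^{-e}h$ with $0\leq e<p$ are uniform and pairwise independent. Let $\xi$ be the number of $e$ with $g^{-e}h\in Y$. Then
$$\Pr(\xi>0)\geq\frac{(\mathbb E\,\xi)^2}{\mathbb E\,\xi^2}=\frac{p\sigma}{1+(p-1)\sigma}\qquad\text{and}\qquad\Pr(\xi=0)\leq(1-\sigma)^2.$$
Choose $g$ such that $\bigcup_{0\leq e<p}g^eY$ has density $\sigma'\geq\Pr(\xi>0)$. Then
$$\frac1{\sigma'}-1\leq\frac1p\Big(\frac1\sigma-1\Big)\qquad\text{and}\qquad1-\sigma'\leq(1-\sigma)^2.$$
Iterate this, starting from $S$. By the first inequality, after $41T+1$ steps the complement has density less than $1/p$. By the second, after $2T$ further steps it has density less than $p^{-4^T}\leq p^{-2T^2}$, so it is empty. We have used at most $44T$ elements.
\end{proof}

We can now prove Theorem~\ref{thm:3}. To each subgroup $H$ of $P$ we attach a pair $(K,X)$, and then we count the pairs that arise.

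Choose $K\leq H$ by Proposition~\ref{prop:few}, and put
$$\Gamma=\{(x,z)\in P\times P\mid[x,z]\in K\}.$$
Lemma~\ref{lem:cover}, applied to $Q=H\times H$ and $S=\Gamma\cap Q$, provides $g_1,\dots,g_{44T}\in H\times H$ such that the set
$$\Gamma^*=\bigcup_{0\leq e_i<p}g_{44T}^{e_{44T}}\cdots g_1^{e_1}\Gamma\ \subseteq\ P\times P$$
contains $H\times H$. For $x\in P$ write $\Gamma^*(x)=\{z\in P\mid(x,z)\in\Gamma^*\}$. Then $H\subseteq\Gamma^*(h)$ for every $h\in H$.

Now we run a version of the Kleitman--Winston procedure. Start with $Z=P$. As long as some $h\in H$ satisfies $|Z\cap\Gamma^*(h)|\leq p^{-T}|Z|$, record one such $h$ and replace $Z$ by $Z\cap\Gamma^*(h)$. The set $Z$ always contains $H$, and $|P|\leq p^{T^2}$, so the procedure stops after at most $T$ steps. For the final $Z$ put
$$X=\{x\in Z\ :\ |Z\cap\Gamma^*(x)|>p^{-T}|Z|\}.$$
Since the procedure has stopped, $H\subseteq X$. This is property (1).

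The pair $(K,X)$ can be reconstructed, without knowing $H$, from a list of $10T$ generators of $K$, the $44T$ elements $g_i\in P\times P$, and the list of at most $T$ recorded elements. Hence the number of pairs that arise is at most
$$|P|^{10T}\cdot|P|^{88T}\cdot|P|^{T+1}\leq|P|^{100T}.$$

It remains to check property (2). By the definition of $X$, the set $\Gamma^*$ contains at least $p^{-T}|X||Z|$ elements of $X\times Z$. It is a union of at most $p^{44T}$ left translates of $\Gamma$, so one translate $(a,b)\Gamma$ contains at least $p^{-45T}|X||Z|$ of them. We apply Proposition~\ref{prop:sets} to $a^{-1}X$ and $b^{-1}Z$ with $E=45T$. As $\ind Z\leq\ind X$ and $\rho\leq\frac87$ (see Appendix~\ref{app}), we obtain
$$\ind K\leq2\rho\ind X+m+5m(45T+m+1)\leq2\rho\ind X+C_0T.$$
This completes the proof of Theorem~\ref{thm:3}, and hence that of Theorem~\ref{thm:1}.

\appendix
\section{The constants in admissible characteristics}\label{app}

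The table lists the admissible primes with $r>0$. In all of its rows $r/m\leq\frac18$, so $\rho\leq\frac87$ and $c_+\leq\frac97$. Equality holds for $A_2$ with $p=3$, where the leading coefficients in (\ref{eq:main}) are $\frac{625}{4136}\approx0.151$ and $\frac{81}{448}\approx0.181$. For every admissible prime that is not listed, $r=0$ and both coefficients equal $\frac18$.

\begin{center}
\renewcommand{\arraystretch}{1.8}
\begin{tabular}{|c|c|c|c|c|c|}\hline
type of $\bG$ & $p$ & $m$ & $r$ & $c_-$ & $c_+$\\ \hline
$A_l$, $l\geq2$ & $p\mid l+1$ & $l^2+2l$ & $1$ & $\frac{pm+p-2}{pm-p+1}$ & $\frac{m+1}{m-1}$\\
$D_l$, $l\geq5$ odd & $2$ & $2l^2-l$ & $1$ & $\frac{2m}{2m-1}$ & $\frac{m+1}{m-1}$\\
$D_l$, $l\geq4$ even & $2$ & $2l^2-l$ & $2$ & $\frac{m}{m-1}$ & $\frac{m+2}{m-2}$\\
$E_6$ & $3$ & $78$ & $1$ & $\frac{235}{232}$ & $\frac{79}{77}$\\
$E_7$ & $2$ & $133$ & $1$ & $\frac{266}{265}$ & $\frac{67}{66}$\\ \hline
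\end{tabular}
\end{center}

\end{document}
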